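\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}

\begin{document}

\title{Convexity of the highest gravity water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We prove Stokes' conjecture that an irrotational gravity wave of extreme form is convex between its crests, for periodic waves at every depth and for solitary waves. The property persists under weak favourable constant vorticity.
\end{abstract}

\section{Introduction}

In 1880 Stokes \cite{St} made two predictions about the highest steady wave, the one whose crests are stagnation points: each crest is a corner of $120^\circ$, and the profile is convex from one crest to the next. A century later such extreme waves were shown to exist on deep water \cite{T}, in finite depth \cite{AT2} and in the solitary case \cite{AT1}. The first prediction was then proved by Amick, Fraenkel and Toland \cite{AFT} and by Plotnikov \cite{P}; see also \cite{VW}.

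The second prediction concerns the whole profile. It is not inherited from the smooth waves that approximate an extreme wave, since these have rounded crests and can be steeper than $30^\circ$ \cite{M3}. On deep water, Plotnikov and Toland \cite{PT} constructed an extreme wave that is convex, and Kobayashi \cite{Ko} gave a computer-assisted proof that the extreme wave is unique. Expansions near the crest were obtained in \cite{G, AF, M2, KL}. To our knowledge the conjecture has remained open for periodic waves of finite depth and for solitary waves. In this paper we prove it in both cases, for every extreme wave that is symmetric and monotone from crest to trough. The same argument gives a short proof on deep water, without computation or any uniqueness theorem.

The proof rests on two symmetries of the Hamiltonian system for water waves, horizontal translation and scaling \cite{BO}. Applied to a steady wave, they give two solutions of the linearized problem. On the surface, the quotient of these solutions is the abscissa at which the tangent line reaches the level of the crests, so convexity amounts to the monotonicity of the quotient. We obtain this from a count of nodal domains and a maximum principle for a function built from the flow force. Several ingredients have precedents. The scaling derivative appears in the monotonicity formula of \cite{VW}, a flow force function is used with the maximum principle in \cite{KLW}, and planar nodal arguments of a similar kind occur in \cite{FL, K}.

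In the nearly-Hamiltonian formulation for constant vorticity due to Constantin, Ivanov and Prodanov \cite{CIP}, the vorticity terms of the energy break the scaling symmetry. This has a geometric effect: with adverse vorticity the profile is concave next to a Stokes corner \cite{KL}. We show in the last section that convexity survives weak favourable vorticity. Strong favourable vorticity is not covered by our method.

\section{Preliminaries}

We use the frame moving with the wave, with the $y$-axis pointing upwards and the origin $O$ at a crest. The fluid occupies $\Omega=\{-a<y<\eta(x)\}$. Its velocity is $(\psi_y,-\psi_x)$, its vorticity is a constant $\omega$, and
\begin{equation}\label{ww}
\begin{cases}
\Delta\psi=-\omega &\text{in }\Omega,\\
\psi=0,\quad |\nabla\psi|^2+2gy=0 &\text{on } y=\eta(x),\\
\psi=-m &\text{on } y=-a.
\end{cases}
\end{equation}
An {\it extreme wave} is a solution with the following properties. The functions $\eta>-a$ and $\psi$ are continuous, even and $2\ell$-periodic in $x$. We have $\eta(0)=0$, and $\eta$ is negative and non-increasing on $(0,\ell)$. The stream function is negative in $\Omega$ and has bounded gradient. Away from the crests, $\eta$ is smooth and $\psi$ is smooth up to the boundary. With this orientation, $\omega>0$ is favourable and $\omega<0$ is adverse.

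For $\omega=0$ we admit two limiting cases. For a {\it deep-water} wave $a=\infty$, and the condition on the bed is replaced by $\nabla\psi\to(0,c)$ as $y\to-\infty$, with $c>0$. For a {\it solitary} wave $\ell=\infty$, and
$$\eta\to d-a,\qquad \nabla\psi=(0,c)+o(1/|x|)\quad\text{as }|x|\to\infty,\qquad c^2>gd .$$
This decay and the inequality $c^2>gd$ are standard properties of solitary waves of elevation \cite{AT1, M1}. Note that $m=cd$ and $a=d+c^2/2g$ in this case.

If $\omega=0$, the maximum principle gives $|\nabla\psi|^2\le 2g|y|$ in $\Omega$, and the first Stokes conjecture \cite{AFT, P, VW} applies. It states that
\begin{equation}\label{corner}
\eta'(x)\to-1/\sqrt3\qquad\text{as }x\downarrow0 .
\end{equation}

Let $D=\{(x,y)\in\overline\Omega:\ 0\le x\le\ell\}$. The boundary of $D$ consists of $O$, the two open arcs
$$S=\{(x,\eta(x)):\ 0<x<\ell\},\qquad A=\{(0,y):\ -a<y<0\},$$
and a remaining part $\Lambda$. We orient $\Lambda$ so that it starts at the trough, descends the line $x=\ell$, and follows the bed towards $x=0$. On deep water only the first piece is present, and for a solitary wave only the second.

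On the surface let $\theta=\arctan\eta'$, let $n=(-\sin\theta,\cos\theta)$ be the outward normal, $dl$ the element of length, and $\kappa=d\theta/dl$. Then $\nabla\psi=Vn$ with $V=\sqrt{-2g\eta}$. Differentiating the surface conditions in (\ref{ww}) tangentially gives
\begin{equation}\label{hess}
(\nabla^2\psi)\,n=\sigma Vn-\frac gV\,(0,1),\qquad \sigma=\kappa+\frac{g\cos\theta}{V^2}-\frac\omega V .
\end{equation}
Hence $w=\psi_x$ satisfies
\begin{equation}\label{w}
\Delta w=0\ \text{ in }\Omega,\qquad \partial_nw=\sigma w\ \text{ on }S,\qquad w=0\ \text{ on }A\cup\Lambda .
\end{equation}
Since $w$ is bounded and $w=-V\sin\theta\ge0$ on $S$, we have $w>0$ in the interior of $D$. By (\ref{w}) and Hopf's lemma, $w>0$ on $S$ as well. Hopf's lemma also gives $w_x>0$ on $A$, $w_x<0$ on the open trough line, and $w_y>0$ on the bed for $0<x<\ell$.

If $\ell<\infty$, then
\begin{equation}\label{trough}
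\eta''(\ell)>0 .
\end{equation}
To see this, take conformal coordinates $(t,s)$ centred at the trough, with $s=0$ on the surface and $t=0$ on the trough line. Comparison with the harmonic function $ts$ shows that $w\ge c_0|ts|$ nearby in $D$, for some $c_0>0$. If $\eta''(\ell)=0$, then $w_t=0$ at the trough, and so $w_{ts}=0$ there by (\ref{w}). Being odd in $t$, the function $w$ would vanish to third order, which is impossible.

Finally, let $G$ be Lipschitz, with compact support in $D\setminus\{O\}$, and zero on $A\cup\Lambda$. Then
\begin{equation}\label{stab}
\iint_D|\nabla G|^2\,dxdy-\int_S\sigma G^2\,dl\ \ge\ \iint_D w^2\Big|\nabla\frac Gw\Big|^2dxdy .
\end{equation}
If $G$ vanishes near $A\cup\Lambda$, equality follows by multiplying $\Delta w=0$ by $G^2/w$. In general one applies this to $(|G|-\varepsilon)_+$ and uses Fatou's lemma.

\section{The convexity of irrotational extreme waves}

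The derivative of $\lambda^{-3/2}\psi(\lambda x,\lambda y)$ at $\lambda=1$ is
$$f=x\psi_x+y\psi_y-\tfrac32\,\psi .$$
This function is even in $x$, and it is continuous at $O$ with $f(O)=0$. By (\ref{hess}), on $S$ we have $\partial_nf=\sigma f-gy/V-V/2$. Since $V^2=-2gy$,
\begin{equation}\label{f}
\Delta f=-\frac\omega2\ \text{ in }\Omega,\qquad \partial_nf=\sigma f\ \text{ on }S .
\end{equation}
The restriction $q$ of $f/w$ to $S$ satisfies
\begin{equation}\label{q}
q=x-\frac{\eta}{\eta'},\qquad \frac{dq}{dx}=\frac{\eta\,\eta''}{(\eta')^2}.
\end{equation}

For the rest of this section $\omega=0$. Then $\psi_y>0$ below the surface, by the maximum principle and even reflection in the bed. On the trough line $f_y=-yw_x-\psi_y/2<0$, and on the bed $f_x=-aw_y<0$. At the trough $f=\eta V<0$. For a solitary wave, as $x\to\infty$,
\begin{equation}\label{far}
f\to-\frac c2\,(y+a)-\frac{c\,(c^2-gd)}{2g}<0 .
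\end{equation}
Thus in all cases
\begin{equation}\label{mono}
f\ \text{ is negative at the start of }\Lambda\text{ and strictly increasing along }\Lambda .
\end{equation}
On deep water, moreover, $f=-cy/2+O(1)\to+\infty$ as $y\to-\infty$.

We can now state our main result.\bigskip

{\bf Theorem 1} {\it Let $(\eta,\psi)$ be an irrotational extreme wave, either periodic on water of finite or infinite depth, or solitary. Then $\eta''>0$ at every point other than a crest.}\bigskip

{\bf Remark} In view of (\ref{corner}), the inclination of the surface decreases strictly from $30^\circ$ at the crest to zero at the trough, or at infinity.$\hfill\Box$\bigskip

The proof uses Kondratiev's theory of elliptic problems in a strip \cite[Chapter 5]{KMR}, which we recall in the form needed. On the strip $\{\xi\in\R,\ |\alpha|<\pi/2\}$ consider the problem
\begin{equation}\label{strip}
\Delta v=p,\qquad v_\alpha-\frac{v}{\sqrt3}=j\quad\text{on }\alpha=\frac\pi2,
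\end{equation}
for functions even in $\alpha$. The function $e^{-\lambda\xi}\cos\lambda\alpha$ solves the homogeneous problem precisely when $\lambda$ is a zero of
$$R(\lambda)=\lambda\sin\frac{\pi\lambda}2+\frac1{\sqrt3}\cos\frac{\pi\lambda}2 .$$
At a zero, $\lambda^2$ is an eigenvalue of a self-adjoint Sturm--Liouville problem. The zeros with positive real part are therefore real, and they are simple. The smallest one, $\mu_1$, lies in $(3/2,2)$, and all the others exceed $3$.

Write $v\in H^k_\tau$ if $e^{\tau\xi}v\in H^k$. If $\tau>0$ and $R(\tau)\ne0$, then (\ref{strip}) defines an isomorphism $v\mapsto(p,j)$ from $H^2_\tau$ onto $H^0_\tau\times H^{1/2}_\tau$. If the data belong to these spaces for two such values of $\tau$, the two solutions differ by a linear combination of the functions $e^{-\mu\xi}\cos\mu\alpha$, where $\mu$ runs over the zeros of $R$ between the two values. Local elliptic estimates convert weighted Sobolev bounds into pointwise bounds, and all the expansions below may be differentiated.\bigskip

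{\it Proof of Theorem 1.} We first find the behaviour of $f$ at the crest, then its sign on $A$, and finally the sign of the curvature.\medskip

{\it Step 1: the crest.} Let $\zeta=t+is$ be the complex potential, with $s=\psi$ and $\zeta=0$ at $O$. It maps $\Omega$ conformally onto a strip or a half-plane. Let $z=x+iy=z(\zeta)$ be the inverse map. On $S$ we have $z'=e^{i\theta}/V$, and Bernoulli's condition gives
\begin{equation}\label{cube}
(V^3)_t=-3g\sin\theta .
\end{equation}
Set $i\zeta=e^{-\xi+i\alpha}$. Then $A$ corresponds to $\alpha=0$, the arc $S$ to $\alpha=\pi/2$, and the crest to $\xi=+\infty$.

By (\ref{corner}) and (\ref{cube}), $V^3/t\to3g/2$ as $t\downarrow0$. The holomorphic function $\log\big((i\zeta)^{1/3}z'\big)$ has bounded imaginary part. For large $\xi$, its real part is bounded and Lipschitz on $\alpha=\pm\pi/2$. Alternating the local H\"older estimates for conjugate functions with (\ref{cube}), we find that this function and all its derivatives in $(\xi,\alpha)$ are bounded for large $\xi$. In particular $z=O(|\zeta|^{2/3})$ and $\nabla\psi=O(|\zeta|^{1/3})$, so that $f=O(e^{-\xi})$.

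The boundary condition in (\ref{f}) becomes $f_\alpha=bf$ on $\alpha=\pi/2$, where
$$b=t\,\sigma|z'|=-\theta_\xi+\frac{g\,t\cos\theta}{V^3}.$$
By (\ref{corner}) and interpolation, $b\to1/\sqrt3$ and $b_\xi\to0$ as $\xi\to\infty$. Take $\xi_0$ large, and let $\chi(\xi)$ be a smooth function equal to $0$ for $\xi\le\xi_0$ and to $1$ for $\xi\ge\xi_0+1$. Then $v=\chi f$ solves (\ref{strip}) with $p$ supported in $\xi_0\le\xi\le\xi_0+1$ and with $j=\beta v$. Here $\beta=b-1/\sqrt3$ for $\xi\ge\xi_0$, and we extend $\beta$ to $\R$ so that it is small in $C^1$. By a Neumann series, this perturbed problem is uniquely solvable both in $H^2_{1/2}$ and in $H^2_{1/2}\cap H^2_{5/4}$. Hence $f=O(e^{-5\xi/4})$.

This improves the convergence of $b$. Writing $z=re^{-i\gamma}$ on $S$, we have
$$f=-Vr\sin(\theta+\gamma),\qquad r\,\frac{d\gamma}{dl}=-\sin(\theta+\gamma).$$
Now $Vr$ is comparable to $t$, and $dl/r$ is comparable to $|d\xi|$. So $\theta+\gamma$ and $d\gamma/d\xi$ are $O(e^{-\xi/4})$, and therefore so is $\theta+\pi/6$. By (\ref{cube}) and interpolation, $\beta$ and its derivatives are $O(e^{-\xi/5})$.

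Consequently $v\in H^2_\tau$ implies $j\in H^{1/2}_{\tau+1/5}$, and we may raise the weight repeatedly. Either $v\in H^2_\tau$ for every $\tau>0$, or
\begin{equation}\label{asy}
f=B\,e^{-\mu\xi}\cos\mu\alpha+O\big(e^{-(\mu+\delta)\xi}\big),\qquad B\ne0,
\end{equation}
for some positive zero $\mu$ of $R$ and some $\delta>0$.

To exclude the first case, let $v_0$ be the trace of $v$ on $\alpha=\pi/2$, and let a hat denote the transform $\int e^{\lambda\xi}(\cdot)\,d\xi$. Multiplying the transformed equation by $\cos\lambda\alpha$ and integrating, we get
$$R(\lambda)\,\widehat{v_0}=\int_0^{\pi/2}\widehat p\,\cos\lambda\alpha\,d\alpha-\cos\frac{\pi\lambda}2\;\widehat{\beta v_0}.$$
Let $\lambda=\tau+ik$ with $\tau\ge3$ an odd integer. Then $|R(\lambda)|\ge(\tau-1)\cosh(\pi k/2)$, while $|\cos\lambda\alpha|\le\cosh(\pi k/2)$. Plancherel's theorem yields
$$(\tau-1-\sup|\beta|)\,\|e^{\tau\xi}v_0\|_{L^2}\le Ce^{\tau(\xi_0+1)}$$
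with $C$ independent of $\tau$. Letting $\tau\to\infty$, we see that $v_0=0$ for $\xi>\xi_0+1$. Then $f$ has zero Cauchy data on an arc of $S$, so $f\equiv0$, contrary to (\ref{mono}). This proves (\ref{asy}).

Since $\mu>1$, the function $\cos\mu\alpha$ changes sign on $(0,\pi/2)$. Hence $D$ contains a curve ending at $O$ on which $f>0$, and another on which $f<0$.\medskip

{\it Step 2: the nodal domains.} By a nodal domain we mean a connected component of $\{f>0\}$ or of $\{f<0\}$ in $D$. We claim that
\begin{equation}\label{both}
\text{a nodal domain that does not meet }\Lambda\text{ meets both }S\text{ and }A .
\end{equation}
Let $N$ be such a domain. It is bounded, because in the two unbounded cases $f$ has a strict sign on the far part of $D$, and this part meets $\Lambda$.

Suppose that $N$ does not meet $S$. Then $N$ and its reflection in $x=0$ form an open subset of $\Omega$ on whose boundary the harmonic function $f$ vanishes. This is impossible.

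Suppose that $N$ does not meet $A$. Let $\rho$ vanish for $|z|\le\varepsilon$, equal $1$ for $|z|\ge2\varepsilon$, and satisfy $|\nabla\rho|\le1/\varepsilon$. Put $G=\rho f$ on $N$ and $G=0$ elsewhere. Testing (\ref{f}) with $\rho G$ shows that the left side of (\ref{stab}) equals $\iint_Nf^2|\nabla\rho|^2$. This tends to zero with $\varepsilon$, since $f(O)=0$. Hence $f/w$ is constant on an open set, and so $f$ is a multiple of $w$ throughout $D$. This contradicts (\ref{mono}), because $w=0$ on $\Lambda$. The claim (\ref{both}) follows.

Next we show that
\begin{equation}\label{none}
\text{no nodal domain meets both }S\text{ and }A .
\end{equation}
Suppose that $N_1$ does. Then it contains a simple arc $\Gamma_1$ from $A$ to $S$, which separates $O$ from $\Lambda$. By Step 1 there is a nodal domain $N_2$ of the opposite sign with $O$ in its closure. It cannot cross $\Gamma_1$, so it does not meet $\Lambda$. By (\ref{both}) it contains an arc $\Gamma_2$ from $A$ to $S$. In the same way, there is a nodal domain $N_3$ of sign opposite to $N_2$ with $O$ in its closure. It lies between $O$ and $\Gamma_2$, and it contains an arc $\Gamma_3$ from $A$ to $S$. But $\Gamma_3$ separates $O$ from $\Gamma_2$, whereas the connected set $N_2$ contains $\Gamma_2$ and points arbitrarily close to $O$. This contradiction proves (\ref{none}).

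By (\ref{both}) and (\ref{none}), every nodal domain meets $\Lambda$. By (\ref{mono}) and Step 1, there are then exactly two of them: a negative one containing the start of $\Lambda$, and a positive one containing its end. The first meets $S$ and the second meets $A$. Using (\ref{none}) again, we conclude that
\begin{equation}\label{sign}
f\ge0\ \text{ on }A,\qquad f\le0\ \text{ on }S .
\end{equation}

For use in Section 4 we record that, in (\ref{asy}),
\begin{equation}\label{lead}
\mu=\mu_1\qquad\text{and}\qquad B>0 .
\end{equation}
Indeed, if $\mu>3$, there are three rays $\alpha=\text{const}$ on which $f$ has alternating signs near $O$. The outer two lie in the same nodal domain. Joining them within it gives a closed curve through $O$ that cuts off the middle ray from $\Lambda$, which is impossible. The sign of $B$ follows from (\ref{sign}).\medskip

{\it Step 3: the curvature.} Let $P=-\frac12|\nabla\psi|^2-gy$ be the pressure relative to the atmosphere. The flow force above a point is
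$$F(x,y)=\int_y^{\eta(x)}\big(P+\psi_y^2\big)\,dy' ,$$
and the horizontal momentum equation gives $\nabla F=-\psi_y\nabla\psi-(0,P)$. Define
$$\Phi=\tfrac32\,\psi\,\psi_y+2F+yP .$$
This function is continuous on $D$ and vanishes on $S\cup\{O\}$. Using $\psi_{yy}=-w_x$, we compute
\begin{align*}
\Phi_x&=-\tfrac12w\psi_y+\tfrac32\psi w_y-y\,(ww_x+\psi_yw_y)=wf_y-fw_y,\\
\Phi_y&=\tfrac12w^2-\tfrac32\psi w_x-y\,(ww_y-\psi_yw_x)=fw_x-wf_x .
\end{align*}
Thus $w^{-2}\nabla\Phi$ is a rotation of $\nabla(f/w)$ by a right angle. Wherever $w>0$,
\begin{equation}\label{Phi}
\operatorname{div}\big(w^{-2}\nabla\Phi\big)=0 .
\end{equation}

We show that $\Phi\le0$ on the boundary of $D$ and at infinity. On $A$ we have $\Phi_y=fw_x\ge0$ by (\ref{sign}), so $\Phi\le0$ there. Along $\Lambda$, with the chosen orientation, the derivative of $\Phi$ with respect to arc length is $f|\nabla w|$. By (\ref{mono}), $\Phi$ first decreases and then increases along $\Lambda$. It therefore suffices to examine the two ends of $\Lambda$.

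At the trough $\Phi=0$. For a solitary wave, substituting the uniform flow in the definition of $\Phi$ shows that $\Phi\to0$ uniformly as $x\to\infty$. If $a<\infty$, the other end of $\Lambda$ is the foot of $A$, where $\Phi\le0$. On deep water $\nabla\Phi$ decays exponentially as $y\to-\infty$, so $\Phi$ tends uniformly to a constant. This constant is the limit along $A$, and so it is not positive.

The function $\Phi$ is not constant on $\Lambda$. The strong maximum principle for (\ref{Phi}) now gives $\Phi<0$ in the interior of $D$. Since $w>0$ on $S$, Hopf's lemma gives $\partial_n\Phi>0$ on $S$. On the other hand, on $S$ we have $\psi_y=V\cos\theta$ and $y=-V^2/2g$, and $\partial_nP=-\sigma V^2$ by (\ref{hess}). Hence
$$\partial_n\Phi=-\frac12V^2\cos\theta+\frac{V^4}{2g}\,\sigma=\frac{V^4}{2g}\,\kappa .$$
So $\kappa>0$ on $S$. Together with (\ref{trough}) and the symmetry of the wave, this proves the theorem.$\hfill\Box$

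\section{Convexity for waves with weak constant vorticity}

We turn to periodic extreme waves of finite depth with small $\omega>0$. By (\ref{f}), the function $f$ is no longer harmonic, and Step 2 fails. Nor can we simply perturb Theorem 1, because near the crest the vorticity term dominates the leading term in (\ref{asy}). We shall see that the two terms have the same sign.

Scale the period to $2\pi$. Let $z(\zeta)$, with $\zeta=t+is$, be the conformal map of the strip $-h<s<0$ onto $\Omega$ such that $z(0)=0$ and $z(\zeta+2\pi)=z(\zeta)+2\pi$. The number $h$ is the {\it conformal mean depth}; it equals the mean of $y+a$ over $s=0$. We fix $g$ and $h$, and consider a sequence of extreme waves with $|\eta'|\le1$ and vorticities $\omega\downarrow0$. Then $\theta=\arg z'$ satisfies $|\theta|\le\pi/4$ throughout the strip. We omit the index of the sequence, and $C,c_0$ denote positive constants independent of it.\medskip

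{\it Upper bounds.} We have $|\eta|\le\pi$ and $a\le h+\pi$. The function $\psi_y+\omega y+i\psi_x$ is bounded, holomorphic and real on the bed, so the maximum principle gives $|\nabla\psi|\le C$. Hence $m\le C$. Put
$$J(t)=\psi_s(t,0)=V|z'| .$$
Since $\psi$ is superharmonic, $ms/h\le\psi\le0$, and so $J\le m/h$. In place of (\ref{cube}) we now have
\begin{equation}\label{cube2}
(V^3)_t=-3gJ\sin\theta .
\end{equation}
It follows that $y(t,0)=-V^2/2g$ is bounded in $C^{2/3}$, and therefore $|z'|\le C|s|^{-1/3}$. The function $\psi-ms/h$ vanishes on both sides of the strip, and its Laplacian in $\zeta$ is $-\omega|z'|^2$. Green's representation of its normal derivative gives
$$|J(t)-J(t')|\le C\omega\int_{-h}^0|s|^{-2/3}\min\Big\{1,\frac{|t-t'|}{|s|}\Big\}\,ds\le C\omega|t-t'|^{1/3},$$
and likewise $|J-m/h|\le C\omega$.\medskip

{\it Lower bounds.} For small $\omega$, (\ref{hess}) gives $\sigma|z'|\ge\theta_t+g|z'|/(2V^2)$ on $S$. Let $r\le r_0=\min\{1,h/2\}$. In (\ref{stab}) take a standard cut-off $G$, equal to $1$ on $[r,2r]\times\{0\}$ and supported in $[r/2,3r]\times[-r,0]$. The Dirichlet integral is conformally invariant, and the term containing $\theta_t$ is bounded after an integration by parts. Thus
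\begin{equation}\label{dyadic}
\int_r^{2r}\frac{|z'|}{V^2}\,dt=\int_r^{2r}\frac{J}{V^3}\,dt\le C .
\end{equation}

On the bed $z'=y_s\ge c_0$, by Poisson's formula for the positive function $y+a$. The mean of $\operatorname{Re}(1/z')$ over a period does not depend on $s$, and $|\theta|\le\pi/4$. So $1/|z'|$ has bounded mean on $s=0$, and $\int_{r_0}^{2r_0}|z'|\,dt\ge c_0$ by the Cauchy--Schwarz inequality. Since $V$ increases with $t$, (\ref{dyadic}) gives $V(2r_0)\ge c_0$. Then (\ref{cube2}) gives $m/h\ge c_0$, whence $J\ge c_0$. Using (\ref{dyadic}) once more, we obtain
\begin{equation}\label{two}
c_0t\le V^3\le Ct,\qquad 0\le t\le\pi .
\end{equation}

We can now bootstrap as in Step 1, using in addition the Schauder estimates for $\psi$ to control $J$. Near the crest, $J$ and $\log\big((i\zeta)^{1/3}z'\big)$ are uniformly bounded with all their derivatives in $(\xi,\alpha)$. Away from the crests the same holds for $\log z'$ in the variable $\zeta$. A subsequence therefore converges, uniformly and smoothly away from the crests, to an irrotational extreme wave.\medskip

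{\it The corner.} Take any waves from the sequence, with repetitions allowed, and any scales $r\to0$. A subsequence of the functions $-\theta(r\zeta)$ converges to a bounded harmonic function $\vartheta$ on the lower half-plane that is odd in $t$. In this limit $J$ becomes constant. From $|z'|=J/V$ and (\ref{cube2}) we get $3\vartheta_s=\sin\vartheta\big/\int_0^t\sin\vartheta$ for $s=0$ and $t>0$, that is,
\begin{equation}\label{nek}
\vartheta(t)=\frac1{3\pi}\int_0^\infty\log\Big|\frac{t+t'}{t-t'}\Big|\;\frac{\sin\vartheta(t')}{\int_0^{t'}\sin\vartheta}\,dt' .
\end{equation}
Here $0\le\vartheta\le\pi/4$, and $\int_0^t\sin\vartheta\ge c_0t$ by (\ref{two}). Restricting the integral in (\ref{nek}) to $(c_0t/2,t)$ shows that $\inf\vartheta>0$. By \cite{AFT}, the only solution of (\ref{nek}) with $\inf\vartheta>0$ and $\sup\vartheta\le\pi/3$ is $\vartheta\equiv\pi/6$. Hence $\theta\to-\pi/6$ as $t\downarrow0$, uniformly along the sequence.\medskip

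{\it The expansion of $f$.} In the variables $(\xi,\alpha)$, the problem (\ref{f}) reads
$$\Delta f=-\frac\omega2|\zeta z'|^2=O(\omega e^{-4\xi/3}),\qquad f_\alpha=bf\quad\text{on }\alpha=\frac\pi2,$$
where
$$b=-\theta_\xi+tJ\Big(\frac{g\cos\theta}{V^3}-\frac{\omega}{V^2}\Big).$$
As before $f=O(e^{-\xi})$ and $b\to1/\sqrt3$, now uniformly. Since $4/3>5/4$, the argument of Step 1 applies with a fixed $\xi_0$. It gives $f=O(e^{-5\xi/4})$, and then, uniformly,
$$\beta=O(e^{-\xi/5}),\qquad |\zeta z'|^2=K e^{-4\xi/3}\big(1+O(e^{-\xi/5})\big),\qquad c_0\le K\le C .$$
On $S$ we also have $w=w_0e^{-\xi/3}\big(1+O(e^{-\xi/5})\big)$ with $c_0\le w_0\le C$.

Write $\chi f=v_1+\omega v_2$, where $v_i\in H^2_{5/4}$ solves (\ref{strip}) with $j=\beta v_i$ and with $p$ equal to
$$p_1=\Delta(\chi f)-\chi\Delta f,\qquad p_2=-\tfrac12\chi\,|\zeta z'|^2,$$
respectively. The function
$$U=-\frac{9K}{32}\,e^{-4\xi/3}\Big(1-\frac23\cos\frac{4\alpha}3\Big)$$
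solves (\ref{strip}) with $p=-\frac12Ke^{-4\xi/3}$ and $j=0$. Raising the weights, we find with $\delta=1/10$ and uniform constants that
$$v_1=Be^{-\mu_1\xi}\cos\mu_1\alpha+O\big(e^{-(\mu_1+\delta)\xi}\big),\qquad v_2=U+O\big(e^{-(4/3+\delta)\xi}\big).$$
The data $p_1$ and $\beta$ converge to those of the limiting irrotational wave, so $v_1$ converges in $H^2_{5/4}$. As the expansion is uniform, $B$ converges to the coefficient in (\ref{asy}), which is positive by (\ref{lead}). On $\alpha=\pi/2$ both $U$ and $\cos\mu_1\alpha$ are negative. Therefore, far enough along the sequence,
\begin{equation}\label{qq}
q=-\omega K_1e^{-\xi}\big(1+O(e^{-\delta\xi})\big)-K_2e^{-(\mu_1-1/3)\xi}\big(1+O(e^{-\delta\xi})\big),
\end{equation}
with $K_1,K_2\ge c_0$.

Differentiating (\ref{qq}) and using (\ref{q}), we see that $\eta''>0$ in a punctured neighbourhood of the crest that does not depend on the wave. On the rest of the half-period, $\eta''>0$ eventually holds by smooth convergence and Theorem 1. Thus every sequence as above has a subsequence of strictly convex waves, and we have proved the following result.\bigskip

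{\bf Theorem 2} {\it Fix the gravitational constant, the period and the conformal mean depth. There is $\omega_0>0$ such that every extreme wave with constant vorticity $0<\omega<\omega_0$ and with $|\eta'|\le1$ satisfies $\eta''>0$ at every point other than a crest.}\bigskip

{\bf Remark} Limiting waves with stagnant crests are obtained in \cite{CSV} for every favourable constant vorticity, and $|\eta'|\le1$ is the slope bound established for favourable vorticity in \cite{SW}. The sign condition on $\omega$ cannot be dropped. For $\omega<0$ the dominant term in (\ref{qq}) changes sign, in agreement with the local concavity proved in \cite{KL}. We do not know whether Theorem 2 holds for all $\omega>0$.$\hfill\Box$

\end{document}
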